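\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\usepackage[hidelinks]{hyperref}

\newcommand{\Fq}{\mathbf F_q}
\newcommand{\coeff}{\mathsf e}
\newcommand{\bA}{\mathbb A}
\newcommand{\bO}{\mathbb O}
\newcommand{\sA}{\mathscr A}
\newcommand{\sW}{\mathscr W}
\newcommand{\sL}{\mathscr L}
\newcommand{\sO}{\mathscr O}
\newcommand{\sN}{\mathscr N}
\newcommand{\tG}{\widetilde G}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\tBun}{\widetilde{\mathrm{Bun}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ver}{Ver}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
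\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{rem}[subsubsection]{Remark}
\newtheoremstyle{void}{}{}{}{}{\bfseries}{.}{ }
  {\thmnumber{#2}\thmnote{ {\mdseries\textit{#3}}}}
\theoremstyle{void}
\newtheorem{void}[subsubsection]{}
\numberwithin{equation}{section}

\title[Genuine automorphic forms modulo $p$]{Genuine automorphic forms modulo $p$ and non-abelian theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that over a global function field of characteristic $p$, the mod $p$ automorphic forms of small weight on a metaplectic cover of a simply laced group of rank at least two are exactly the non-abelian theta functions. For large $p$, their multiplicities are given by the Verlinde formula.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

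Zhao \cite{Zh}, following V.~Lafforgue \cite[\S14]{La}, decomposes the cusp forms on a cover of a reductive group over a global function field according to $L$-parameters. That theorem has $\ell$-adic coefficients, for $\ell$ different from the characteristic $p$, and it does not give the dimensions of the summands. Much less is known with coefficients of characteristic $p$. To our knowledge, even the local theory of covers describes the supersingular representations only for the double cover of $\GL_2(\mathbf Q_p)$ (\emph{cf.}~\cite{KP, Wi}).

In this article we determine one part of the mod $p$ automorphic spectrum completely, for every nontrivial metaplectic cover of a split simply connected, simply laced group of rank at least two, and with arbitrary ramification. This part is cut out by a condition on the weight at a single place. It turns out to be supersingular at every unramified place, to carry an action of the affine Kac--Moody groups, and to have spaces of non-abelian theta functions as its multiplicity spaces.

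\subsection{Small forms}

\begin{void}
Let $X$ be a smooth, projective, geometrically connected curve of genus $g_X$ over a finite field $\Fq$ of characteristic $p$. Write $F$ for its function field, $\bA$ for the ad\`eles and $\bO$ for the integral ad\`eles. Our coefficient field is $\coeff := \overline{\mathbf F}_q$.

Let $G$ be split, simply connected and almost simple, \emph{simply laced and of rank at least two}. Thus $G$ is $\SL_r$ with $r \ge 3$, $\mathrm{Spin}_{2r}$ with $r \ge 4$, or of type $E$. For an effective divisor $D$ on $X$, let $\Bun_{G,D}$ be the stack of $G$-bundles trivialized along $D$. Let $\sL$ be the pullback to $\Bun_{G,D}$ of the positive generator of the Picard group of $\Bun_G$, and let $\tBun_{G,D}$ be the complement of the zero section in $\sL^{-1}$. Then
$$
\tBun_{G,D}(\Fq) = G(F)\backslash \tG(\bA)/K_D,
$$
where $K_D \subset G(\bO)$ is the principal congruence subgroup and $\tG(\bA)$ is a central extension of $G(\bA)$ by $\Fq^\times$. The pushouts of this extension are the metaplectic covers of $G(\bA)$.
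\end{void}

\begin{void}
Throughout, we fix an integer $k$ with
\begin{equation}
\label{eq-range}
1 \le k < q - q/p.
\end{equation}
Let $\sA$ be the space of functions $v : G(F)\backslash\tG(\bA) \to \coeff$ which are right invariant under some $K_D$ and satisfy $v(cg) = c^k v(g)$ for $c \in \Fq^\times$. We call its elements \emph{genuine automorphic forms}, or simply \emph{forms}.

No nontrivial cover is excluded by \eqref{eq-range}. Indeed, \eqref{eq-range} says that the coefficient of $q/p$ in the $p$-adic expansion of $k$ is not $p-1$, and the automorphisms of $\coeff$ permute the digits cyclically. So every nontrivial character $\Fq^\times \to \coeff^\times$ is conjugate to one satisfying \eqref{eq-range}.
\end{void}

\begin{void}
A \emph{non-abelian theta function} of level $k$ is a section of $\sL^k$ over $\Bun_{G,D}\otimes\coeff$. It is the same as a regular function on $\tBun_{G,D}\otimes\coeff$ which is homogeneous of degree $k$. Its restriction to $\Fq$-points is therefore a form.

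These forms satisfy a local condition. Let $x$ be a place with residue field $\kappa_x$ and uniformizer $t$. For $s \in \kappa_x$ and a point $y \in X(\coeff)$ over $x$, write $s_y \in \coeff$ for the value of $s$ at $y$. Every function from $\kappa_x$ to an $\coeff$-vector space is uniquely a combination of the monomials $\prod_{y\mid x} s_y^{d_y}$ with $d_y \le q-1$. We say that it has \emph{degree $\le k$} if only exponents $d_y \le k$ occur.

We call $v \in \sA$ \emph{small at $x$} if it is $G(\sO_x)$-invariant and the function
$$
\kappa_x \to \sA,\qquad s \mapsto u_\alpha(s/t)\,v
$$
has degree $\le k$. Here $u_\alpha$ is a root subgroup; the condition depends neither on $\alpha$ nor on $t$. In geometric terms, $v$ has degree $\le k$ along the Hecke lines at $x$.
\end{void}

\begin{thmx}
\label{thmx-main}
Let $D$ be an effective divisor and $x$ be a place outside $D$. Restriction to $\Fq$-points is an isomorphism
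$$
H^0(\Bun_{G,D}\otimes\coeff, \sL^k) \xrightarrow{\ \simeq\ } \{v \in \sA^{K_D} \mid v \text{ is small at } x\}.
$$
\end{thmx}

\begin{rem}
Smallness is a condition on Serre weights. The elements $u_\alpha(s/t)$ and $u_{-\alpha}(st)$ generate a copy of $\SL_2(\kappa_x)$. For $k \le p-2$, a nonzero $G(\sO_x)$-invariant form is small at $x$ exactly when it generates an \emph{irreducible} representation of this finite group (\emph{cf.}~Remark \ref{rem-irreducible}).

Theorem \ref{thmx-main} thus says that one relation at one place forces a function on $\Fq$-points to be algebraic. In particular, a small form over $\Fq$ extends uniquely to a small form over every finite extension of $\Fq$.
\end{rem}

\subsection{Multiplicities}

\begin{void}
\label{void-weights}
Let $\sW \subset \sA$ be the set of forms which are small at some place.

Let $S$ be a finite set of places. For each $y \in X(\coeff)$ over $S$, choose a dominant weight $\mu_y$ with $\langle \mu_y, \theta^\vee\rangle \le k$, where $\theta$ is the highest root. The tensor product $\Delta_\mu := \bigotimes_y \Delta(\mu_y)$ of Weyl modules is a representation of $G(\bO)$. It also defines a vector bundle $\mathscr E_\mu$ on $\Bun_G \otimes\coeff$. Write $\Ver(g_X,k,\mu)$ for the Verlinde number, \emph{i.e.}~the dimension of the space of complex conformal blocks with these data.
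\end{void}

\begin{thmx}
\label{thmx-multiplicity}
The set $\sW$ is an admissible $\tG(\bA)$-subrepresentation of $\sA$, consisting of compactly supported forms. There is a canonical isomorphism
\begin{equation}
\label{eq-multiplicity}
\Hom_{G(\bO)}(\Delta_\mu, \sW) \simeq H^0(\Bun_G\otimes\coeff, \sL^k \otimes \mathscr E_\mu^\vee).
\end{equation}
The dimension of this space is at least $\Ver(g_X,k,\mu)$. Equality holds when $p$ exceeds a bound depending only on $G$, $k$, $g_X$ and $\deg S$.
\end{thmx}

\begin{void}
For example, for $G = \SL_r$ and large $p$, the everywhere unramified small forms span a space of dimension
$$
\Big(\frac{r}{r+k}\Big)^{g_X} \sum_{\substack{I \subset \{1,\dots,r+k\}\\ |I| = r}}\ \prod_{i\in I,\, j\notin I} \Big|2\sin\frac{\pi(i-j)}{r+k}\Big|^{g_X-1}.
$$
Hecke eigenvalues do not separate these forms: every spherical Hecke operator supported away from the identity coset kills them (Proposition \ref{prop-hecke}). On the other hand, each of them is the reduction of a genuine cusp form in characteristic zero (Proposition \ref{prop-lifting}), to which the decomposition of \cite{Zh} applies.
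\end{void}

\begin{rem}
Let us state what is not done here. We do not describe the quotient $\sA/\sW$, and we do not attach Galois representations to small forms. The proof does not cover $\SL_2$ or groups which are not simply laced. For small $p$, we do not decide whether \eqref{eq-multiplicity} has the same dimension as in characteristic zero.
\end{rem}

\subsection{Outline of the proof}

\begin{void}
We restrict a small form to the orbits of a subgroup $N \simeq \mathbb G_a^2$ spanned by two root subgroups. This gives functions on finite vector spaces $H^1(X,\sN)$. For a theta function, they come from polynomials of degree $\le k$ along every direction supported at one point of $X$. We call these \emph{wheel polynomials}.

The first step is to show that the same holds for a small form. The obstruction is a family of binary forms indexed by the vertices of the tree of a subgroup $\SL_2(F_x)$ normalizing $N$. Smallness forces this family to be infinitely divisible by $t$, so it vanishes.
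\end{void}

\begin{void}
A wheel polynomial is determined by its values at $\Fq$-points, although its total degree may be much larger than $q$. Evaluating it at $\coeff$-points defines operators $u_\alpha(c)$ on $\sW$ for parameters $c$ which are not rational over $\Fq$. The second step is to verify Steinberg's relations for these operators and to compute the action of $K_2$. This makes $\sW$ a representation of the Kac--Moody groups over $\coeff$, and the theta function attached to $v$ is $g \mapsto (gv)(1)$.
\end{void}

\subsection{Convention}

\begin{void}
The letters $x$, $z$ denote places, and $y$ denotes a point of $\bar X := X\otimes\coeff$. We regard $\kappa_x$ as a subfield of $\sO_x$. We write $\bar F := F\otimes\coeff$ and $F_x \otimes \coeff = \prod_{y\mid x}\bar F_y$. The ring of integers of $\bar F_y$ is $\bar\sO_y$, the restricted product of the $\bar F_y$ is $\bar\bA$, and $\bar\bO := \prod_y \bar\sO_y$.

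For a finite set of places $S$, we put $F_S := \prod_{x\in S}F_x$ and $\bar F_S := F_S\otimes\coeff$. The preimage in $\tG(\bA)$ of the ad\`elic points away from $S$ is $\tG(\bA^S)$. Groups act on functions by right translation. A form is \emph{spherical at $x$} if it is $G(\sO_x)$-invariant. We fix $T \subset B\subset G$ and a Chevalley system $(u_\alpha)$.
\end{void}

\part{Unipotent subgroups}

\section{Preparation}

In this section, we recall the properties of the cover that we use and show that small forms have compact support.

\subsection{The cover}

\begin{void}
The line bundle $\sL$ and the corresponding central extension of the loop group are constructed in all characteristics, and in families, in \cite{Fa}. Identifying the centers of the local extensions $\tG(\bar F_y)$ gives a central extension
$$
1 \to \coeff^\times \to \tG(\bar\bA) \to G(\bar\bA) \to 1,
$$
split over $G(\bar F)$ and over $G(\bar\bO)$. By Weil uniformization,
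$$
\tBun_{G,D}(\coeff) = G(\bar F)\backslash\tG(\bar\bA)/\bar K_D,
$$
where $\bar K_D \subset G(\bar\bO)$ is the principal congruence subgroup and $\coeff^\times$ acts by scaling $\sL^{-1}$. The group $\tG(\bA)$ consists of the points fixed by Frobenius.

Since $\coeff^\times$ is uniquely $p$-divisible, every nilpotent subgroup of $G(\bar\bA)$ of $p$-power exponent lifts uniquely to $\tG(\bar\bA)$. We use these lifts without further comment. They are compatible with conjugation and with both splittings. For $\beta \ne -\alpha$, they satisfy
\begin{equation}
\label{eq-commutator}
u_\beta(b)\,u_\alpha(a)\,u_\beta(-b) = u_\alpha(a)\,u_{\alpha+\beta}(\pm ab),
\end{equation}
where the last factor is omitted if $\alpha+\beta$ is not a root.
\end{void}

\begin{void}
For a root $\alpha$ and a uniformizer $t$ at $y$, there is an algebraic homomorphism $j : \SL_2(\coeff) \to \tG(\bar F_y)$ with
\begin{equation}
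\label{eq-affine-root}
j\begin{pmatrix}1&s\\0&1\end{pmatrix} = u_\alpha(s/t),\quad
j\begin{pmatrix}1&0\\s&1\end{pmatrix} = u_{-\alpha}(st),\quad
j\begin{pmatrix}c^{-1}&0\\0&c\end{pmatrix} = c\cdot\alpha^\vee(c)^{-1}.
\end{equation}
The last formula says that $\sL$ has degree one on a Hecke line. The product over $y \mid x$ restricts to a homomorphism $j : \SL_2(\kappa_x) \to \tG(\bA)$. We write $w := \left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and $e_1$, $e_2$ for the standard basis.
\end{void}

\begin{void}
\label{void-separation}
By weak approximation, $G(F)\,\tG(\bA^S)$ is dense in $\tG(\bA)$ for every finite set $S$. A form is therefore determined by its values on $\tG(\bA^S)$.
\end{void}

\subsection{Support of small forms}

\begin{lem}
\label{lem-homogeneous}
Let $v$ be small at $x$. There is a polynomial map $\Psi : \prod_{y\mid x}\coeff^2 \to \sA$, homogeneous of degree $k$ in each factor, such that $j(m)v = \Psi(me_2)$ for all $m \in \SL_2(\kappa_x)$.
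\end{lem}

\begin{proof}
By \eqref{eq-affine-root}, $j(m)v$ depends only on $me_2 = (a,b)$, and scaling $(a,b)$ by $c$ multiplies it by $\prod_y c_y^k$. Let $\Psi$ be the homogenization of $s \mapsto u_\alpha(s/t)v$. The required identity holds for $b \ne 0$. At $(a,b) = (1,s)$, its left side is $j(w)u_\alpha(-s/t)v$. So the difference of the two sides is a function of $s$ of degree $\le k$ supported at $s = 0$. It vanishes because $k < q-1$.
\end{proof}

\begin{rem}
\label{rem-irreducible}
By Lemma \ref{lem-homogeneous}, a form spherical at $x$ is small exactly when it is the image of the extremal vector under a map from the tensor product, over $y\mid x$, of the Weyl modules of weight $k$. For $k \le p-2$, this tensor product is the unique irreducible representation of $\SL_2(\kappa_x)$ with the given character on its extremal line.
\end{rem}

\begin{prop}
\label{prop-support}
Fix $D$ and $x \notin D$. The forms in $\sA^{K_D}$ which are small at $x$ are all supported over one finite subset of $\Bun_{G,D}(\Fq)$.
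\end{prop}

\begin{proof}
Let $v$ be such a form. Let $g = b\kappa$, with $b$ lying over $B(\bA)$ and $\kappa \in G(\bO)$, and write $|\theta(b)| = q^{d(b)}$. The function $a \mapsto v(u_\theta(a)g)$ on $\bA$ is invariant under $F + \theta(b)\bO(-D)$. By Riemann--Roch, it is constant if $d(b) > 2g_X - 2 + \deg D$.

Suppose that $d(b) > 2g_X - 2 + \deg D + 2\deg x$. We claim that $v(g) = 0$. We may assume $\kappa_x = 1$. Let $g'$ be the product of $g$ with a lift of $\theta^\vee(t)$. This decreases $d(b)$ by $2\deg x$, so $v(g'u_\theta(s/t))$ is independent of $s \in \kappa_x$. Apply Lemma \ref{lem-homogeneous} with $\alpha = \theta$. Since $k>0$, we get $v(g'j(w)) = \Psi(e_1)(g') = 0$. As $g'j(w) \in g\cdot\Fq^\times G(\sO_x)$, the claim follows.

By reduction theory \cite{Ha}, every point has a representative $b\kappa$ such that $|\alpha(b)|$ is bounded below by a fixed constant for all simple roots $\alpha$. Only finitely many points have such a representative with $d(b)$ bounded above.
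\end{proof}

\section{Wheel polynomials}

In this section, we define wheel polynomials and show that they are determined by their values at rational points. We then prove that small forms restrict to wheel polynomials (Theorem \ref{thm-wheel}).

\subsection{Definitions}

\begin{void}
Let $N$ be a vector group over $F$. Put $\Omega_N := \Hom_F(N(F),\Omega_F)\otimes\coeff$ and $R := \Sym_\coeff \Omega_N$. An element $\omega \in \Omega_N$ defines the linear form $a \mapsto \sum_y \Res_y \omega(a)$ on $N(\bar\bA)/N(\bar F)$, so we view $R$ as a ring of polynomial functions on this space.

A \emph{lattice} is a compact open $\bO$-submodule $\Lambda \subset N(\bA)$. It defines a vector bundle $\sN$ on $X$. The linear forms vanishing on $\Lambda$ make up the subspace
$$
V_\Lambda := H^0(\bar X, \sN^\vee\otimes\Omega_X) \subset \Omega_N,
$$
which is dual to $\big(N(\bA)/(N(F) + \Lambda)\big)\otimes\coeff$ by Serre duality.

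Let $E_\Lambda$ be the total space of $\sN\otimes\Omega_X^{-1}$ over $\bar X$. It is a smooth irreducible variety, and $V_\Lambda$ is the space of fiberwise linear regular functions on it. Its fiber at $y$ is $t^{-1}\bar\Lambda_y/\bar\Lambda_y$, where $\bar\Lambda_y$ is the $\bar\sO_y$-span of $\Lambda$. Each $\xi \in E_\Lambda(\coeff)$ thus defines a vector in $V_\Lambda^\vee$, and these vectors span $V_\Lambda^\vee$.
\end{void}

\begin{void}
For $\xi \in V_\Lambda^\vee$, define the divided derivatives on $\Sym V_\Lambda$ by
$$
P(a + c\xi) = \sum_{n\ge0} c^n (\partial_\xi^{(n)}P)(a).
$$
We call $P \in \Sym V_\Lambda$ a \emph{wheel polynomial} if $\partial_\xi^{(n)}P = 0$ for all $n>k$ and all $\xi\in E_\Lambda(\coeff)$.

This condition is closed in $\xi$, so it suffices to check it over almost all $y$. In particular, it does not depend on $\Lambda$. Wheel polynomials form a graded subspace of $R$, stable under translations and under pullback along $\bar F$-linear maps.
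\end{void}

\begin{void}
Let $C$ be the space of locally constant functions $N(\bA)/N(F) \to \coeff$. Let $\Fil_d\, C$ consist of the restrictions of polynomials of degree $\le d$.

Choose an $\Fq$-basis of $\Hom_F(N(F),\Omega_F)$ containing a basis of $V_\Lambda$. The monomials with exponents $<q$ form a basis of $C$, and those lying in $\Sym V_\Lambda$ form a basis of $C^\Lambda$. Hence the associated graded spaces of $C$ and $C^\Lambda$ are
$$
R^\flat := R/(\omega^q : \omega\in\Omega_N),\qquad R^\flat_\Lambda := \Sym V_\Lambda/(\omega^q : \omega\in V_\Lambda) \subset R^\flat.
$$
The operators $\partial_\xi^{(n)}$ with $n<q$ act on $R^\flat_\Lambda$. We call an element of $R^\flat_\Lambda$ \emph{wheel} if it is killed by $\partial_\xi^{(n)}$ for all $k<n<q$ and $\xi\in E_\Lambda(\coeff)$. Again, this does not depend on $\Lambda$.
\end{void}

\subsection{Lifting}

\begin{prop}
\label{prop-lift}
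Every wheel element of $R^\flat_\Lambda$ is the image of a unique wheel polynomial in $\Sym V_\Lambda$.
\end{prop}

\begin{proof}
Choose a basis $(\xi_i)$ of $V_\Lambda^\vee$ consisting of points of $E_\Lambda$. Let $R_0$ be the space of polynomials of degree $<q$ in each of the dual coordinates. It maps isomorphically onto $R_\Lambda^\flat$, it is stable under divided derivatives, and it contains all wheel polynomials. This proves uniqueness.

Let $P \in R_0$ have wheel image. Then $\partial_\xi^{(n)}P = 0$ for $k<n<q$ and $\xi\in E_\Lambda(\coeff)$. Suppose that this vanishing holds for $k<n<r$, where $r\ge q$ is a power of $p$. We show that
$$
Q(\xi) := \partial_\xi^{(r)}P
$$
vanishes on $E_\Lambda$. This suffices by induction, because for $r\le n<pr$ the operator $\partial^{(n)}_\xi$ is a nonzero multiple of $\partial_\xi^{(n-r)}\partial_\xi^{(r)}$.

For $\xi\in E_\Lambda(\coeff)$ and $\eta\in V_\Lambda^\vee$, we have
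$$
\partial^{(r)}_{\xi+\eta}P = \sum_{i=0}^r \partial_\eta^{(i)}\partial_\xi^{(r-i)}P,
$$
and the terms with $0<i<r-k$ are zero. So $Q - Q(\xi)$ vanishes at $\xi$ to order at least $r-k$. By \eqref{eq-range}, this order exceeds $r/p$.

Let $f$ be a coordinate of $Q$, viewed as a regular function on $E_\Lambda$. Suppose that $f = f_1^{r'}$ for a power $r' < r$ of $p$. Then $f_1 - f_1(\xi)$ vanishes to order at least two at every $\xi$. Thus $df_1 = 0$, and $f_1$ is a $p$th power. It follows that $f$ is the $r$th power of a regular function. This function is homogeneous of degree one, so it belongs to $V_\Lambda$. It vanishes at every $\xi_i$, since $P\in R_0$. Hence it is zero.
\end{proof}

\begin{cor}
\label{cor-identity}
Let $P$ be a wheel polynomial.
\begin{enumerate}
\item If $P$ vanishes on $N(F_x)$ for one place $x$, then $P=0$.
\item If the restriction of $P$ to $N(\bA)$ is invariant under a lattice $\Lambda$, then $P\in\Sym V_\Lambda$.
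\end{enumerate}
\end{cor}

\begin{proof}
Suppose $P \ne 0$ and let $P_d$ be its top homogeneous component. By Proposition \ref{prop-lift}, its image in $R^\flat$ is nonzero, so $P$ does not vanish on $N(\bA)$. Since $N(F)+N(F_x)$ is dense in $N(\bA)$, this proves (1).

In (2), the image of $P_d$ lies in $R^\flat_\Lambda$. Its wheel lift in $\Sym V_\Lambda$ equals $P_d$ by uniqueness. We subtract $P_d$ and conclude by induction on $d$.
\end{proof}

\subsection{From one place to all places}

\begin{void}
Call a function in $C$ \emph{wheel} if it is the restriction of a wheel polynomial, necessarily unique.

A \emph{plane} is a subgroup $N = U_\alpha U_{\alpha'}$ of $G$ such that $\beta := \alpha-\alpha'$ is a root. It is a vector group, on which the subgroup $\SL_2$ attached to $\beta$ acts by the standard representation. By our assumptions on $G$, every root subgroup $U_\alpha$ lies in a plane.

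Every plane is conjugate under the Weyl group to one normalized by $B$. Indeed, we may first arrange $\alpha=\theta$. Using the stabilizer of $\theta$, we may then arrange that $\beta$ is simple.
\end{void}

\begin{thm}
\label{thm-wheel}
Let $v\in\sA$ be spherical at $x$. Then $v$ is small at $x$ if and only if the function $a \mapsto v(ag)$ on $N(\bA)$ is wheel for every plane $N$ and every $g\in\tG(\bA)$.
\end{thm}

\begin{void}
The condition is sufficient. Indeed, let $h \in\tG(\bA^x)$. By Corollary \ref{cor-identity}(2), the wheel polynomial extending $a\mapsto v(ah)$ lies in $\Sym V_\Lambda$ for a lattice with $\Lambda_x = N(\sO_x)$. So $s\mapsto (u_\alpha(s/t)v)(h)$ has degree $\le k$, and \S\ref{void-separation} applies.

For the converse, let $v\in\sA^{K_D}$ be small at $x \notin D$. We may assume that $B$ normalizes $N$. By the Iwasawa decomposition and the density of $B(F)$ in $B(F_x)$, we may write $g = \gamma h\kappa$ with $\gamma\in B(F)$, $h\in\tG(\bA^x)$ and $\kappa\in G(\sO_x)$. The element $\gamma$ acts linearly on $N$, and $hv$ is small at $x$. After replacing $v$ by $hv$ and enlarging $D$, we may therefore assume $g=1$.
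\end{void}

\begin{void}
Identify $N$ with $\mathbb G_a^2$ so that $u_\beta(b)$ acts by $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$. Let $\widetilde M\subset\tG(\bA)$ be the preimage of the subgroup $\SL_2(F_x)$ attached to $\beta$. For $m\in\widetilde M$, put
$$
\varphi_m(a) := v(am),\qquad \Lambda_m := m\cdot\bO(-D)^2.
$$
The family $(\varphi_m)$ in $C$ has the following properties:
\begin{enumerate}
\item[(a)] $\varphi_m$ is $\Lambda_m$-invariant;
\item[(b)] $\varphi_{mc\kappa} = c^k\varphi_m$ for $c\in\Fq^\times$ and $\kappa\in\SL_2(\sO_x)$;
\item[(c)] $s\mapsto\varphi_{m u_\beta(s/t)}$ has degree $\le k$ on $\kappa_x$.
\end{enumerate}

Furthermore, all $\varphi_m$ lie in $\Fil_d\,C$ for one $d$. To see this, let $\sN_m$ be the vector bundle defined by $\Lambda_m$. Its degree is independent of $m$. If $v(am)\ne0$, then $\sN_m$ is a subsheaf of the adjoint bundle of the $G$-bundle defined by $am$, and that $G$-bundle lies in a finite set by Proposition \ref{prop-support}. A vector bundle on $X$ has finitely many subsheaves of given rank and degree. So $h^1(X,\sN_m)$ is bounded as long as $\varphi_m \neq 0$, and $\varphi_m$ has degree at most $(q-1)h^1(X,\sN_m)$.

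The next lemma therefore completes the proof of Theorem \ref{thm-wheel}.
\end{void}

\begin{lem}
\label{lem-descent}
Every family $(\varphi_m)_{m\in\widetilde M}$ in $\Fil_d\,C$ satisfying \textup{(a)}, \textup{(b)} and \textup{(c)} consists of wheel functions.
\end{lem}

\begin{proof}
Let $\varphi^\flat_m\in R^\flat_{\Lambda_m}$ be the class of $\varphi_m$ in degree $d$. It suffices to show that all $\varphi_m^\flat$ are wheel. Indeed, the lift of Proposition \ref{prop-lift} is linear, so the lifts again satisfy (a)--(c). Subtracting them gives a family in $\Fil_{d-1}C$, and we conclude by induction.

Fix $n$ with $k<n<q$, a linear form $\lambda$ on $R^\flat$, and a point $y$ over $x$. The function $\xi\mapsto\lambda(\partial_\xi^{(n)}\varphi^\flat_m)$ is regular on $E_{\Lambda_m}$ and homogeneous of degree $n$. We restrict it to the generic fiber and trivialize $\Omega_F$ at $x$ by $dt$. This gives a binary form $\sigma_m$ of degree $n$ over $\bar F_y$ such that $\sigma_m\circ m$ has coefficients in $\bar\sO_y$. The family $(\sigma_m)$ satisfies (b) and (c), since $\sigma_m$ depends $\coeff$-linearly on $\varphi_m^\flat$. We must show that it is zero.

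Suppose not. After dividing all $\sigma_m$ by one power of $t$, we may assume that all $\sigma_m\circ m$ are integral and that one of them is nonzero modulo $t$. A nonzero binary form of degree $n<q$ does not vanish on all of $\mathbb P^1(\kappa_x)$. By (b), we can thus find $m$ such that $\sigma_m(me_1)$ is a unit.

For $s\in\kappa_x$, put $m_s := m u_\beta(s/t)$, and let $c(s)\in\coeff$ be the reduction of $\sigma_{m_s}(m_se_1)$. Then $c(0)\ne0$. In variables $Y$, $Z$, we have
$$
t^n(\sigma_{m_s}\circ m)(Y/t,\,Z) = (\sigma_{m_s}\circ m_s)(Y - s_yZ,\,tZ) \equiv c(s)\,(Y-s_yZ)^n \pmod t.
$$
By (c), the left side has degree $\le k$ in $s$. Hence $c(s)s_y^i$ has degree $\le k$ whenever $\binom ni\ne0$ in $\coeff$. In particular, $c$ has degree $\le k$.

Pick a monomial occurring in $c$, and let $e\le k$ be its exponent of $s_y$. By Lucas's theorem, one can pass from $0$ to $n$ through integers $i$ with $\binom ni\ne0$ in $\coeff$, in steps of size at most $q/p$. Since $e + n > k$, one of these integers satisfies
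$$
k<e+i\le k+q/p\le q-1.
$$
The monomials of $c$ are distinct characters of $\kappa_x^\times$, and they remain distinct after multiplication by $s_y^i$. So $c(s)s_y^i$ contains a monomial in which $s_y$ has exponent $e+i$. This is a contradiction.
\end{proof}

\begin{cor}
\label{cor-admissible}
A form in $\sW$ is small at every place where it is spherical. The set $\sW$ is an admissible subrepresentation of $\sA$, consisting of compactly supported forms.
\end{cor}

\begin{proof}
The wheel condition in Theorem \ref{thm-wheel} is linear, stable under $\tG(\bA)$, and independent of $x$. The rest follows from Proposition \ref{prop-support}.
\end{proof}

\part{Theta functions}

\section{The Kac--Moody action}

In this section, we extend the action of $\tG(\bA)$ on $\sW$ to $\tG(\bar\bA)$ and deduce Theorem \ref{thmx-main}.

\subsection{Root operators}

\begin{void}
Let $N$ be a plane or a root subgroup. For $v\in\sW$, write $P_v^N$ for the wheel polynomial extending $v|_{N(\bA)}$, and $P^\alpha_v$ if $N = U_\alpha$. By Corollary \ref{cor-identity}(1), $P^N_v$ restricts to $P_v^\alpha$ when $U_\alpha\subset N$, and
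\begin{equation}
\label{eq-equivariance}
P^N_{bv}(a) = P^N_v(a+b),\qquad P^N_{\gamma v}(\gamma a\gamma^{-1}) = P^N_v(a)
\end{equation}
for $b\in N(\bA)$ and for root elements $\gamma\in G(F)$ normalizing $N$.
\end{void}

\begin{prop}
\label{prop-operator}
Let $S$ be a finite set of places, $c\in\bar F_S$ and $v\in\sW$. There is a unique form $u_\alpha(c)v\in\sW$ such that
$$
(u_\alpha(c)v)(h) = P^\alpha_{hv}(c)\qquad\text{for all } h\in\tG(\bA^S).
$$
For fixed $v$ and bounded $c$, these forms lie in a finite-dimensional subspace of $\sW$.
\end{prop}

\begin{proof}
Uniqueness follows from \S\ref{void-separation}. Put $\psi(h) := P^\alpha_{hv}(c)$. Choose open ideals $\mathfrak b\subset\mathfrak a$ of $\sO_S := \prod_{x \in S}\sO_x$, contained in its radical, such that $v$ is fixed by all $u_\beta(\mathfrak a)$ and $c\mathfrak b\subset\mathfrak a\otimes\coeff$. For $\gamma\in G(F)\cap G(\sO_S)$, write $\gamma = \gamma_S\gamma^S$ with $\gamma_S\in G(\sO_S)$ and $\gamma^S\in\tG(\bA^S)$. Let $\Gamma$ be the group of those $\gamma$ which satisfy $\psi(\gamma^Sh) = \psi(h)$ for all $h$.

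Let $\gamma = u_\beta(b)$, with $\beta\ne-\alpha$ and $b\in F\cap\mathfrak b$. Put $N := U_{\alpha+\beta}U_\alpha$ if $\alpha+\beta$ is a root, and $N := U_\alpha$ otherwise. Then $\gamma$ normalizes $N$, and $\gamma_S$ fixes $hv$. By \eqref{eq-equivariance},
$$
\psi(\gamma^Sh) = P^N_{\gamma hv}(u_\alpha(c)) = P^N_{hv}(\gamma^{-1}u_\alpha(c)\gamma).
$$
The last argument differs from $u_\alpha(c)$ by an element of $N(\mathfrak a\otimes\coeff)$, under which $P^N_{hv}$ is invariant by Corollary \ref{cor-identity}(2). Hence $\gamma\in\Gamma$.

The ring $F\cap\sO_S$ is a principal ideal domain, and $-\alpha$ is a sum of two roots. By \eqref{eq-commutator}, $\Gamma$ therefore contains $u_\beta(F\cap\mathfrak b^2)$ for \emph{all} roots $\beta$. The identity
\begin{equation}
\label{eq-torus}
u_\beta(a)\,u_{-\beta}(b) = u_{-\beta}\Big(\frac b{1+ab}\Big)\,\beta^\vee(1+ab)\,u_\beta\Big(\frac a{1+ab}\Big)
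\end{equation}
and the decomposition of the big cell now show that $\Gamma$ contains $G(F)\cap K$, where $K\subset G(\sO_S)$ is the principal congruence subgroup of level $\mathfrak b^4$.

Consequently, $\psi$ extends to a $K$-invariant form on $\tG(\bA) = G(F)\tG(\bA^S)K$. The construction is linear in $v$ and commutes with $\tG(\bA^S)$. So the result is small at every place outside $S$ at which $v$ is spherical, and it belongs to $\sW$. For bounded $c$, the group $K$ can be chosen uniformly, and the last assertion follows from admissibility.
\end{proof}

\begin{lem}
\label{lem-properties}
The operator $u_\alpha(c)$ commutes with $\tG(\bA^S)$, is unchanged if we enlarge $S$ and extend $c$ by zero, and is right translation if $c\in F_S$. Furthermore:
\begin{enumerate}
\item For each plane $N$, these operators define an action of $N(\bar F_S)$, and $(av)(h) = P^N_{hv}(a)$ for $a \in N(\bar F_S)$ and $h \in \tG(\bA^S)$.
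\item If $v$ is fixed by $u_\alpha(t^n\sO_x)$, then it is fixed by $u_\alpha(t^n\sO_x\otimes\coeff)$, and $c\mapsto u_\alpha(ct^{n-1})v$ is a polynomial on $\kappa_x\otimes\coeff$ of degree $\le k$ in each coordinate $c_y$.
\item The relation \eqref{eq-commutator} holds for $a\in\bar F_S$ and $b\in F_S$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertions are immediate from the definition.

(1) Let $U_\alpha\subset N$. The wheel polynomials $P^N_{u_\alpha(c)v}$ and $a\mapsto P_v^N(a + u_\alpha(c))$ agree on $N(\bA^S)$ by \eqref{eq-equivariance}. They are thus equal. Applying this to $hv$ gives the assertion.

(2) By Corollary \ref{cor-identity}(2), for $h\in\tG(\bA^x)$ we have $P^\alpha_{hv}\in\Sym V_\Lambda$ for a lattice with $\Lambda_x = t^n\sO_x$. Now use the wheel condition at the points over $x$.

(3) By (2), both sides applied to $v$ are locally constant in $b$, so we may assume $b\in F$. Write $\gamma := u_\beta(b) = \gamma_S\gamma^S$ and choose $N$ as in the proof of Proposition \ref{prop-operator}. For $a\in N(\bar F_S)$ and $h \in \tG(\bA^S)$, left invariance under $\gamma$ and \eqref{eq-equivariance} give
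$$
(\gamma_Sav)(h) = (av)((\gamma^S)^{-1}h) = P^N_{(\gamma^S)^{-1}hv}(a) = P^N_{h\gamma_Sv}(\gamma a\gamma^{-1}) = ((\gamma a\gamma^{-1})\gamma_Sv)(h). \qedhere
$$
\end{proof}

\subsection{Steinberg relations}

\begin{prop}
\label{prop-steinberg}
The relation \eqref{eq-commutator} holds on $\sW$ for all $a,b\in\bar F_S$.
\end{prop}

\begin{proof}
Put $N := U_{\alpha+\beta}U_\beta$ if $\alpha+\beta$ is a root, and $N := U_\beta$ otherwise. Let $\iota_a(b)\in N(\bar F_S)$ be the product $u_\alpha(-a)u_\beta(b)u_\alpha(a)$ computed in $G$. It is linear in $b$. All our operators commute with $\tG(\bA^S)$, so it suffices to prove
\begin{equation}
\label{eq-value}
(u_\alpha(-a)u_\beta(b)u_\alpha(a)v)(1) = P_v^N(\iota_a(b))
\end{equation}
for every $v\in\sW$. We fix $v$ and enlarge $S$ so that $v$ is spherical outside $S$.

Both sides of \eqref{eq-value} are locally constant in $a$. By Riemann--Roch, we may thus assume that $a$ comes from an element of $\bar F$ with at most simple poles outside $S$. Write $a_z$ for its component at a place $z\notin S$.

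Let $\sW_0\subset\sW$ be the subspace fixed by $u_\alpha(\sO_z)$ for all $z\notin S$. It contains $v$ and is stable under the operators at $S$. By Lemma \ref{lem-properties}(2) and interpolation, $u_\alpha(a_z)$ acts on $\sW_0$ as a fixed linear combination of translations by elements of $u_\alpha(F_z)$. It therefore commutes on $\sW_0$ with the operators at $S$. Consider the automorphism
$$
\tau := u_\alpha(a)\prod_{z\notin S}u_\alpha(a_z)
$$
of $\sW_0$, in which almost all factors are trivial. It preserves the value at $1$, by Lemma \ref{lem-properties}(1) and the invariance of polynomials in $R$ under $U_\alpha(\bar F)$.

The left side of \eqref{eq-value} is thus
$$
(\tau^{-1}u_\beta(b)\tau v)(1) = (u_\beta(b)\tau v)(1) = P^\beta_{\tau v}(b),
$$
a wheel polynomial in $b$. The right side is also a wheel polynomial in $b$, because $\iota_a$ is now defined over $\bar F$. They agree for $b\in F_S$ by Lemma \ref{lem-properties}(3). Hence they are equal by Corollary \ref{cor-identity}(1).
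\end{proof}

\begin{void}
\label{void-global}
We obtain an action of the Steinberg group $\St(\bar F_y)$ on $\sW$ for each $y$. The actions at distinct points commute. For $u_\alpha$ and $u_\beta$ with $\beta\ne-\alpha$, this is \eqref{eq-commutator} with $ab=0$. The case $\beta = -\alpha$ follows by writing $u_{-\alpha}$ as a commutator.

For $a\in\bar\bA$, we define $u_\alpha(a)v$ using the components of $a$ at a sufficiently large set $S$. By Lemma \ref{lem-properties}(1), the operators $u_\alpha(a)$ with $a\in\bar F$ preserve the value at $1$.
\end{void}

\subsection{The center}

\begin{void}
The kernel $Z_y$ of $\St(\bar F_y)\to G(\bar F_y)$ is central. It is generated by the symbols $\{a,b\}$, which are bimultiplicative and satisfy $\{a,1-a\} = \{a,-a\} = 1$ (\emph{cf.}~\cite[\S\S6--7]{St}). The map $\St(\bar F_y)\to\tG(\bar F_y)$ is surjective by \eqref{eq-affine-root}. It restricts to a homomorphism $\delta_y : Z_y\to\coeff^\times$.

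For a unit $b$ we have $\{t,1-tb\} = \{b,1-tb\}^{-1}$, and the elements $1-tb$ generate $1+t\bar\sO_y$. So $Z_y$ is generated by the symbols of two units and the $\{t,c\}$ with $c\in\coeff^\times$. Evaluating on these generators shows that $\delta_y$ is the tame symbol or its inverse.
\end{void}

\begin{prop}
\label{prop-center}
The group $Z_y$ acts on $\sW$ by the character $\delta_y^k$.
\end{prop}

\begin{proof}
Let $x$ be the place below $y$. First suppose that $v$ is spherical at $x$. A symbol of two units is a word in $u_{\pm\alpha}(\bar\sO_y)$, so it fixes $v$.

To treat $\{t,c\}$, take $\Psi$ as in Lemma \ref{lem-homogeneous}. The span of its values is spanned by the vectors $\Psi(s,1)$ with $s \in \kappa_x$, which are fixed by $u_\alpha(\sO_x)$. It is also spanned by the vectors $\Psi(1,s)$, which are fixed by $u_{-\alpha}(t^2\sO_x)$. By Lemma \ref{lem-properties}(2), both sides of each of the identities
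$$
u_\alpha(s/t)\Psi(a,b) = \Psi(a+sb,b),\qquad u_{-\alpha}(st)\Psi(a,b) = \Psi(a,b+sa)
$$
have degree $\le k$ in every coordinate of $s,a,b\in\kappa_x\otimes\coeff$. The identities hold on $\kappa_x$, so they hold identically.

Let $h_{-\alpha}(\cdot)$ denote the standard torus elements of $\St(\bar F_y)$. The element $h_{-\alpha}(ct)h_{-\alpha}(t)^{-1}$ is a word in $u_\alpha(\coeff/t)$ and $u_{-\alpha}(\coeff t)$ which represents $\mathrm{diag}(c^{-1},c)$. It therefore multiplies $v = \Psi(e_2)$ by $c^k$. The element $h_{-\alpha}(c)$ fixes $v$. So the symbol $h_{-\alpha}(ct)h_{-\alpha}(t)^{-1}h_{-\alpha}(c)^{-1}$ acts on $v$ by $c^k$. Its image under $\delta_y$ is $c$, by \eqref{eq-affine-root}.

Now let $v$ be arbitrary and $a,b\in\bar F_y^\times$. Choose $S\ni x$ outside which $v$ is spherical. Choose $a',b'\in\bar F^\times$ close to $a,b$ at $y$, and close to $1$ at the other points over $S$. The operator $\prod_{y'}\{a',b'\}_{y'}$ commutes with $\tG(\bA)$. It preserves the value at $1$ by \S\ref{void-global}, so it is the identity. By the spherical case and local constancy, we get
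$$
\{a,b\}_y\,v = \prod_{y'\nmid S}\delta_{y'}\{a',b'\}^{-k}\,v = \delta_y\{a,b\}^k\,v,
$$
where the second equality is Weil reciprocity.
\end{proof}

\begin{cor}
\label{cor-action}
The action of $\tG(\bA)$ on $\sW$ extends to an action of $\tG(\bar\bA)$ in which $c\in\coeff^\times$ acts by $c^k$. Evaluation at $1$ is $G(\bar F)$-invariant, and $\sW^{K_D} = \sW^{\bar K_D}$ for every $D$.
\end{cor}

\begin{proof}
By Proposition \ref{prop-center}, the groups $\tG(\bar F_y)$ act. The groups $G(\bar\sO_y)$, $G(F_x)$ and $G(\bar F)$ are generated by root subgroups. This gives all assertions but the last.

Let $x$ have multiplicity $n>0$ in $D$, and let $y \mid x$. By Lemma \ref{lem-properties}(2), $\sW^{K_D}$ is fixed by the groups $u_\alpha(t^n\bar\sO_y)$ and by their conjugates under $G(\Fq)$. By \eqref{eq-torus}, the group they generate contains the congruence subgroup of level $2n$. It then equals the one of level $n$, because the Lie algebra $\mathfrak g$ is spanned by the $G(\Fq)$-conjugates of root vectors.
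\end{proof}

\subsection{Algebraicity}

\begin{proof}[Proof of Theorem \ref{thmx-main}]
Let $\Theta$ be the union of the spaces $H^0(\Bun_{G,D}\otimes\coeff,\sL^k)$, viewed as a space of functions on $\tG(\bar\bA)$.

Let $v\in\sW^{K_D}$. By Corollary \ref{cor-action}, the formula $\bar v(g) := (gv)(1)$ defines a function on $\tBun_{G,D}(\coeff)$. It is homogeneous of degree $k$ and extends $v$. To see that it is regular, fix $g$ and consider morphisms
$$
\mathbb G_m\times\mathbb G_a^r\to\tBun_{G,D}\otimes\coeff,\qquad (c_0,c_1,\dots,c_r)\mapsto c_0\,g\prod_{i=1}^r \kappa_iu_{\alpha_i}(c_ia_i)\kappa_i^{-1},
$$
where $a_i\in\bar F_{y_i}$ and $\kappa_i\in G(\Fq)$. The tangent space of $\Bun_{G,D}$ at $g$ is a finite-dimensional quotient of $\bigoplus_y\mathfrak g(\bar F_y)$. For suitable choices, the morphism is therefore smooth at $(1,0,\dots,0)$. The pullback of $\bar v$ is a polynomial, by repeated use of Proposition \ref{prop-operator}. These regular functions on smooth charts agree on the fiber products, which are reduced. So they descend to an element $\bar v\in H^0(\Bun_{G,D}\otimes\coeff,\sL^k)$.

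Conversely, let $\vartheta\in H^0(\Bun_{G,D}\otimes\coeff,\sL^k)$. For $y\notin D$, the function $m\mapsto\vartheta(gj(m))$ is regular in $me_2$ and homogeneous of degree $k$, so it is a binary form of degree $k$. Hence the restriction $\res\vartheta$ to $\tG(\bA)$ is small at every place outside $D$. For the same reason, $\vartheta|_{U_\alpha(\bar\bA)}$ is a wheel polynomial, so it equals $P^\alpha_{\res\vartheta}$.

Applying this to the translates of $\vartheta$ shows that $\res : \Theta\to\sW$ commutes with the root operators, hence with $\tG(\bar\bA)$. Thus $\vartheta(g) = (g\res\vartheta)(1)$, and $\res$ is inverse to $v\mapsto\bar v$. By Corollary \ref{cor-admissible}, $\sW^{K_D}$ is the space of forms in $\sA^{K_D}$ which are small at $x$.
\end{proof}

\section{Multiplicities}

In this section, we prove Theorem \ref{thmx-multiplicity}, whose first assertion is Corollary \ref{cor-admissible}. We then relate $\sW$ to Hecke operators and to cusp forms in characteristic zero. We identify $\sW$ with $\Theta$.

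\subsection{The Verlinde formula}

\begin{void}[Construction of \eqref{eq-multiplicity}]
A $G(\bO)$-equivariant map $f : \Delta_\mu\to\sW$ takes values in $\sW^{K_D}$, for $D$ the reduced divisor on $S$. Let $x\in S$ and $e \in \Delta_\mu$. Both $f(u_\alpha(c)e)$ and $u_\alpha(c)f(e)$ have degree $\le k$ in each coordinate of $c\in\kappa_x\otimes\coeff$, by the bound on $\mu$ and by Lemma \ref{lem-properties}(2). They agree on $\kappa_x$, so they are equal. Thus $f$ is $G(\bar\bO)$-equivariant. By Theorem \ref{thmx-main} and descent along $\Bun_{G,D}\to\Bun_G$, such maps are the sections of $\sL^k\otimes\mathscr E_\mu^\vee$.
\end{void}

\begin{void}
\label{void-classical}
Let $\hat{\mathfrak g}_{\mathbf Z}$ be the affine Lie algebra of the Chevalley form $\mathfrak g_{\mathbf Z}$, with central element $\mathbf c$. Let $V$ be the quotient of its enveloping algebra by the left ideal generated by $\mathfrak g_{\mathbf Z}[t]$, $\mathbf c-k$ and $(e_\theta t^{-1})^{k+1}$. Then $V\otimes\mathbf Q$ is the integrable vacuum module of level $k$. Consider a curve with points labeled by $\mu$ and a further point $y_0$. Let $A$ be the ring of functions regular away from $y_0$, and put
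$$
\mathscr C := (V\otimes\Delta_\mu)_{\mathfrak g(A)}.
$$

We use the following results \emph{in characteristic zero} (\emph{cf.}~\cite{TUY, BL, Fa1, KNR, LS}). Both $\mathscr C$ and $H^0(\Bun_G,\sL^k\otimes\mathscr E_\mu^\vee)$ have dimension $\Ver(g_X,k,\mu)$. For each $n \ge 1$, the quotient of $V\otimes\mathbf Q$ by $t^{-n}\mathfrak g[t^{-1}]\cdot(V\otimes\mathbf Q)$ is finite-dimensional.
\end{void}

\begin{void}[The lower bound]
Lift $\bar X$ and its marked points to the Witt ring $W(\coeff)$. The bundle $\sL^k\otimes\mathscr E_\mu^\vee$ extends to the corresponding stack $\Bun_G$, which is smooth over $W(\coeff)$ with irreducible fibers. The order of vanishing along the special fiber defines a norm on the space of sections over the generic fiber. Its unit ball is free of rank $\Ver(g_X,k,\mu)$ and consists of the sections over $W(\coeff)$. Its reduction modulo $p$ injects into \eqref{eq-multiplicity}.
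\end{void}

\begin{lem}
\label{lem-upper}
For $p>k$, the space \eqref{eq-multiplicity} embeds into the dual of $\mathscr C$.
\end{lem}

\begin{proof}
Choose $y_0$ not over $S$. The affine Lie algebra at $y_0$ acts on $\Theta$, and spherical vectors satisfy the relations defining $V$. So an equivariant map $f : \Delta_\mu\to\Theta$ extends to a map $V\otimes\Delta_\mu\to\Theta$, with image $U$, say. Composing with evaluation at $1$ gives a linear form on $\mathscr C$.

We claim that $U$ is stable under $\tG(\bar F_{y_0})$. Write $u_\alpha(ct^{-i}) = \sum_n c^ne_i^{(n)}$. On a given form, $e_i^{(n)}$ vanishes for $n>0$ and $i\ll0$. Expanding the wheel condition in a formal variable $\zeta$ at $y_0$, we find
$$
\Big(\sum_i e_i\zeta^i\Big)^{(n)} = 0\quad\text{on }\sW,\text{ for all }n>k.
$$
Apply a monomial $\prod_ie_i^{(n_i)}$ to a given form, and suppose that $n := n_i>k$ for some $i$. The coefficient of $\zeta^{ni}$ in the relation expresses it through monomials with the same $\sum n_i$ and $\sum in_i$, but with larger $\sum i^2n_i$. Only finitely many such monomials act nontrivially on the given form. So after finitely many steps all exponents are $\le k<p$. The resulting monomials belong to the enveloping algebra, which proves the claim.

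The space $U$ is also stable under $G(\bar\bO)$. Every $G$-bundle on $\bar X\setminus y_0$ is trivial, so $\tG(\bar\bA) = G(\bar F)\tG(\bar F_{y_0})G(\bar\bO)$. Hence $U=0$ if evaluation at $1$ vanishes on it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmx-multiplicity}]
It remains to show that $\dim\mathscr C\le\Ver(g_X,k,\mu)$ for large $p$. The pointed curves in question occur in finitely many families over affine schemes of finite type over $\mathbf Z$, equipped with a local parameter at $y_0$. In such a family, $\mathscr C$ is a quasi-coherent sheaf whose formation commutes with base change.

Put $n := 2g_X+1$. The ring $A$ contains a function with leading term $t^{-i}$ for each $i\ge n$. Hence $\mathscr C$ is generated by lifts of homogeneous generators of $V'\otimes\Delta_\mu$, where $V' := V/t^{-n}\mathfrak g_{\mathbf Z}[t^{-1}]V$.

The graded pieces of $V'$ are finitely generated, and almost all of them are finite by \S\ref{void-classical}. After inverting finitely many primes, $n$ consecutive pieces vanish. Since $V'$ is generated from the vacuum by operators of degree $<n$, all later pieces vanish as well. So $\mathscr C$ becomes coherent. The locus where its fiber has dimension greater than $\Ver(g_X,k,\mu)$ is then closed and has no point of characteristic zero. It lies over finitely many primes.
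\end{proof}

\subsection{Hecke operators and cusp forms}

\begin{prop}
\label{prop-hecke}
Let $v\in\sW$ be spherical at $x$. Every element of the genuine spherical Hecke algebra at $x$ which vanishes on $G(\sO_x)$ kills $v$.
\end{prop}

\begin{proof}
Take $\alpha=\theta$ in \eqref{eq-affine-root}. A nontrivial element of the affine Weyl group which is minimal in its coset modulo the finite Weyl group ends in the affine simple reflection. By the Bruhat decomposition, the nontrivial cosets in $G(F_x)/G(\sO_x)$ are therefore represented by a disjoint union of sets
$$
\{h\,u_{-\theta}(st)\,j(w)\mid s\in\kappa_x\},\qquad\text{with } h\,u_{-\theta}(st)\,h^{-1}\in G(\sO_x).
$$
A bi-invariant function is constant on each such set. The contribution of the set is thus a multiple of $h\sum_s\Psi(1,s)$, which vanishes because $k<q-1$.
\end{proof}

\begin{prop}
\label{prop-lifting}
Identify $\coeff$ with the residue field of $\overline{\mathbf Z}_p$. Every $v\in\sW$ is the reduction of a $\overline{\mathbf Z}_p$-valued cusp form, possibly of higher level, which is genuine for the Teichm\"uller lift of $c \mapsto c^k$.
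\end{prop}

\begin{proof}
Fix a place $x$. For $n\ge1$, let $J$ be the Moy--Prasad subgroup at the barycenter of the standard alcove whose depth is $n$ plus the inverse of the Coxeter number. Its top quotient is the product of the root groups of the affine roots $\alpha_i+n$, where $\alpha_i$ runs over the simple affine roots. Choose a character $\psi : J\to\mu_p$ of this quotient which is nontrivial on each factor.

The support of $v$ is compact. For large $n$, we can thus find a compact open subgroup $J\times K^x$ of $G(\bO)$ which fixes $v$ and acts freely on the image of its support in $G(F)\backslash G(\bA)$. Since $\psi$ reduces to the trivial character, $v$ lifts orbit by orbit to a compactly supported genuine function on which $J$ acts by $\psi$.

This function is cuspidal. Indeed, the gradients of the $\alpha_i$ satisfy a linear relation with positive coefficients. So by the Iwasawa decomposition, the unipotent radical of any proper parabolic subgroup over $F_x$ contains an Iwahori conjugate of one of the above root groups. The character $\psi$ is nontrivial on this conjugate, which forces the constant terms to vanish.
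\end{proof}

\appendix

\section{Related works}

In this section, we compare our results with the literature and indicate the origin of the ideas that we borrow.

\subsection{Covers and theta functions}

\begin{void}
Roots of $\sL$ have been used to geometrize covers since Lysenko's work \cite{Ly}, and they are the setting of \cite[\S14]{La}. These works, like \cite{Zh}, use $\ell$-adic characters of $\Fq^\times$. We use the inclusion $\Fq^\times\subset\coeff$ instead, which turns the sections of $\sL^k$ themselves into automorphic forms.

On the local side, Koziol and Peskin \cite{KP} classify the irreducible admissible genuine mod $p$ representations of the double cover of $\mathrm{Sp}_{2n}$ in terms of supersingular ones. Witthaus \cite{Wi} treats the double cover of $\GL_2(\mathbf Q_p)$. We know of no earlier global multiplicity formula for covers with coefficients in the defining characteristic.
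\end{void}

\begin{void}
Non-abelian theta functions in positive characteristic are studied by Faltings \cite{Fa}. The wheel condition is the relation $e_\theta(\zeta)^{k+1}=0$ of Lepowsky and Primc \cite{LP}, in the dual form used by Feigin and Stoyanovsky \cite{FS}. The rewriting argument in Lemma \ref{lem-upper} comes from these works. For $\SL_2$ over $\mathbf C$, theta functions were described as polynomials on extension spaces by Bertram \cite{Be} and Thaddeus \cite{Th}. The comparison with functions on rational points, in Proposition \ref{prop-lift} and Lemma \ref{lem-descent}, appears to be new.

Proposition \ref{prop-lifting} uses a device of Scholze \cite{Sc} and of Fintzen and Shin \cite{FSh}: a cuspidal type of $p$-power order is trivial modulo $p$.
\end{void}

\subsection{Conditions along lines}

\begin{void}
Theorem \ref{thmx-main} has finite-dimensional predecessors. Ronan and Smith \cite{RS} recover representations of finite Chevalley groups from data on the spherical building. Kaufman and Ron \cite{KR} recognize polynomials over $\Fq$ by their restrictions to affine subspaces. In their theorem, lines suffice in the same range of degrees as \eqref{eq-range}.

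Dinur, Liu and Zhang \cite{DLZ} impose degree conditions along lines in certain coset complexes of $\SL_3$. They bound the dimension of the resulting spaces from below using polynomials of bounded total degree, and they ask for its exact value. Their complexes are not the double coset spaces considered here, so Theorem \ref{thmx-main} answers the analogous question for $\Bun_{G,D}(\Fq)$ and not theirs.
\end{void}

\end{document}
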